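\documentclass[preprint,amsmath,amssymb,aps,pra,nofootinbib]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\DW}{|\mathrm{DW}\rangle}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\begin{document}

\title{Exact Late-Time Entanglement and Domain-Wall Relaxation
in the Anisotropic Spin-1/2 Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The entanglement of neighboring qubits in the XXZ chain is determined
analytically at long times after a quench. For every anisotropy
$|J_z|>1$, a sharp domain wall is proved to relax locally to an explicit
mixture of kink ground states. The wall emits magnon bound states that
form a determinantal point process, and their recoil fixes the mixture.
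This gives the limiting concurrence of every bond. Only finitely many
bonds stay entangled, and the central bond is separable in a whole
interval above $|J_z|=1$. At $|J_z|=1$ the time-averaged concurrence
vanishes, and the transferred magnetization lies between $c\sqrt t$ and
$c'\sqrt t\ln t$, so the transport exponent is exactly $1/2$. For the
N\'eel state, the time-averaged state of a neighboring pair is entangled
precisely when $|J_z|>1$. No hydrodynamic or string hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}

A quench turns a product state of a spin chain into an entangled one,
and it is natural to ask how much of this entanglement remains between
neighboring qubits \cite{Amico}. Ren and Zhu \cite{RenZhu} studied the
question for the XXZ chain, starting from the N\'eel state and from a
domain wall. Their simulations of 60 sites showed that the concurrence
survives for some anisotropies and dies out for others.

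The stationary correlations after the N\'eel quench have since been
obtained by the quench action method \cite{Wouters}. For the domain
wall, the free-fermion point is solved \cite{Antal}, and generalized
hydrodynamics describes the ballistic regime $|J_z|<1$ \cite{Collura}.
Less is known for $|J_z|\ge1$. When $|J_z|>1$ the wall freezes
\cite{Gobert}. The limit of its return probability is known
\cite{Mossel}, and the return amplitude is a Fredholm determinant
\cite{Stephan}, but the frozen profile has been described numerically
and semiclassically \cite{MPP}. At $|J_z|=1$, early simulations
suggested that the transferred magnetization grows roughly as $t^{0.6}$
\cite{Gobert}. The return probability \cite{Stephan}, longer simulations
\cite{MMK} and the classical Landau--Lifshitz equation
\cite{Gamayun,MPP} point instead to $t^{1/2}$, possibly with a
logarithmic factor. Recent microscopic proofs of transport exponents
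(see Ref.~\cite{Takasan} and references therein) concern infinite
temperature, where the isotropic exponent is different. To our
knowledge, the final state of the easy-axis wall has not been derived,
and the exponent of the isotropic wall has not been proved.

Both problems are solved in this paper. Section II defines the model and
the concurrence. Section III gives a short exact treatment of the N\'eel
quench, followed by the two main results, Theorems 2 and 3, on the
domain wall. Section IV discusses the results and what they leave open.

\section{Hamiltonian and Concurrence}

The open chain has sites $x=-L+1,\dots,L$ and Hamiltonian
\begin{equation}
H=\sum_{x=-L+1}^{L-1}\left[2(\sigma^+_x\sigma^-_{x+1}
+\sigma^-_x\sigma^+_{x+1})+J_z\sigma^z_x\sigma^z_{x+1}\right].
\end{equation}
The limit $L\to\infty$ is taken at fixed $t$, before $t\to\infty$. For
local observables it exists and does not depend on fields at the two
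ends \cite{LR}.

Both initial states have definite magnetization. Let
$\rho_{\up\up},\dots,\rho_{\dn\dn}$ be the probabilities of the four
configurations of the bond $(x,x+1)$, and let
$\gamma=\langle\sigma^+_x\sigma^-_{x+1}\rangle$. The concurrence is then
\cite{Wootters}
\begin{equation}\label{conc}
C_{x,x+1}=2\max\left\{0,\;|\gamma|-\sqrt{\rho_{\up\up}\rho_{\dn\dn}}\right\}.
\end{equation}

For $\Delta=|J_z|\ge1$, write $2\Delta=q+q^{-1}$ with $0<q\le1$, and put
$\tau=q^2$. Let $e_x$ annihilate parallel spins on the bond $(x,x+1)$
and act on $|\up\dn\rangle,|\dn\up\rangle$ as
\begin{equation}
e_x=\begin{pmatrix}q&-1\\-1&q^{-1}\end{pmatrix},\qquad \cH=\sum_xe_x .
\end{equation}
Up to a constant and end fields, $H=-2\cH$ for $J_z=\Delta$. For
$J_z=-\Delta$ one finds $H=2\cH$ after rotating every second spin by
$\pi$ about the $z$ axis. The domain wall $\DW$ has up spins at $x\le0$
and down spins at $x\ge1$. Since $\DW$ and $\cH$ are real, reversing
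time only conjugates the state. After a rescaling of time, both signs of
$J_z$ are therefore covered by
\begin{equation}
\psi_t=e^{-it\cH}\DW .
\end{equation}

\section{Pairwise Entanglement at Long Times}

\subsection{Anisotropy Quench from the N\'eel State}

\begin{theorem}
Let the N\'eel state evolve under $H$, and put
$m(t)=\langle\sigma^z_0\rangle$ and $a(t)=\rho_{\up\up}$. On every bond,
\begin{equation}\label{neel}
C(t)=2\max\left\{0,\;\sqrt{J_z^2a^2+(\dot m/16)^2}-a\right\}.
\end{equation}
In every limit point of the time-averaged state, $a>0$ and
$C=2a\max\{0,|J_z|-1\}$.
\end{theorem}

\begin{proof}
The state is invariant under a unit translation combined with a spin
flip. Hence $\rho_{\up\up}=\rho_{\dn\dn}=a$, the spin current alternates
in sign, and the energy current is uniform. Each bond thus keeps its
energy, $4\,\mathrm{Re}\,\gamma+J_z(4a-1)=-J_z$, so
$\mathrm{Re}\,\gamma=-J_za$. The continuity equation for the spin gives
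$|\dot m|=16|\mathrm{Im}\,\gamma|$. This proves Eq.~(\ref{neel}).

A limit point $\omega$ of the time averages is stationary, so it has
$\mathrm{Im}\,\gamma=0$. If it had $a=0$, it would be the equal mixture
of the two N\'eel states. That mixture is not stationary, because
$\omega([H,A])=-1$ for $A=|\up\dn\up\dn\rangle\langle\up\up\dn\dn|$.
\end{proof}

At $|J_z|=1$ the concurrence vanishes exactly when $\dot m=0$. This
explains the repeated loss and revival seen in Ref.~\cite{RenZhu}.

\subsection{Domain Wall Quench in the Easy-Axis Chain}

Let $\Delta>1$ and $(\tau)_K=\prod_{j=1}^K(1-\tau^j)$. For
$m\in\mathbb Z$, take the sharp wall whose last up spin is at $m$, and
sum all configurations reached from it by finitely many exchanges. Give
each the amplitude $(\tau)_\infty^{1/2}q^{d}$, where $d$ is the total
displacement of the up spins. The resulting unit vector $\Omega_m$ is
annihilated by every $e_x$. These are the kink ground states
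\cite{kinks}.

A bound state of $n\ge1$ magnons (a string) with rapidity $\theta$ will
be labeled by $\alpha=q^ne^{i\theta}$. Let $\nu$ be the measure
$d\theta/2\pi$ on each circle $|\alpha|=q^n$. Define a random finite set
of strings by giving $r\ge0$ points the probability
\begin{equation}\label{dpp}
\frac{(\tau)_\infty}{r!}\,
\det\left[\frac{\alpha_s\bar\alpha_{s'}}{1-\alpha_s\bar\alpha_{s'}}
\right]_{s,s'=1}^{r}\;\prod_{s=1}^r d\nu(\alpha_s).
\end{equation}
Let $K_L$ and $K_R$ be the total lengths $\sum n_s$ of the strings in
the upper and lower half planes. Put $K=K_L+K_R$, $X=K_L-K_R$ and
$P_m=\Pr(X=m)=P_{-m}$.

The kernel in Eq.~(\ref{dpp}) is $\sum_{a\ge1}\alpha^a\bar\beta^a$, and
the powers $\alpha^a$ are orthogonal on each circle. The Fredholm
expansion therefore gives
\begin{equation}\label{gen}
\mathbb E\,y^rz^K=(\tau)_\infty\prod_{a\ge1}
\left(1+\frac{yz\tau^a}{1-z\tau^a}\right),\qquad
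w_K:=\Pr(K)=\frac{(\tau)_\infty\,\tau^K}{(\tau)_K},
\end{equation}
where the second formula follows from Euler's identity at $y=1$. In
particular Eq.~(\ref{dpp}) is normalized. The same expansion gives
\begin{equation}\label{Pm}
\sum_mP_me^{im\xi}=(\tau)_\infty\det\Big[\delta_{ab}
+\sum_{n\ge1}q^{n(a+b)}G_{a-b}(n\xi)\Big]_{a,b\ge1},
\end{equation}
with $G_0(y)=\cos y$, $G_k(y)=-2\sin y/(\pi k)$ for odd $k$, and $G_k=0$
otherwise.

\begin{theorem}
For every $\Delta>1$ and every observable $A$ on finitely many sites,
\begin{equation}\label{main}
\lim_{t\to\infty}\lim_{L\to\infty}\langle\psi_t|A|\psi_t\rangle
=\sum_{m\in\mathbb Z}P_m\langle\Omega_m|A|\Omega_m\rangle .
\end{equation}
\end{theorem}

\begin{corollary}
Define
\begin{equation}
\kappa(x)=\sum_{j\ge1}(-1)^{j-1}\tau^{j(j-1)/2+jx},\quad
\bar n_x=\sum_mP_m\kappa(x-m),\quad
d_x=\frac{\bar n_x-\bar n_{x+1}}{1-\tau}.
\end{equation}
Then $C_{x,x+1}(t)$ converges to
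\begin{equation}\label{Cinf}
C_x^\infty=2\max\left\{0,\;qd_x-
\sqrt{(\bar n_x-d_x)(1-\bar n_x-\tau d_x)}\right\}.
\end{equation}
(i) $C^\infty_0>0$ for $\Delta\ge4/3$, and
$C_0^\infty=\Delta^{-1}-\frac14\Delta^{-2}+O(\Delta^{-3})$.\\
(ii) There is a $\Delta_0>1$ such that $C_0^\infty=0$ for
$1<\Delta<\Delta_0$.\\
(iii) Only finitely many $C_x^\infty$ are nonzero. For $\Delta\ge3/2$,
all those with $|x|\ge3$ vanish.
\end{corollary}

We first solve a scattering problem for finitely many magnons, then
reduce the domain wall to it, and finally deduce the Corollary.

\subsubsection{Emission of strings}

Let $\phi_K$ be the unit vector with $K$ up spins (magnons) in an
infinite chain of down spins, with amplitudes proportional to
$q^{x_1+\dots+x_K}$ on $1\le x_1<\dots<x_K$.

\begin{lemma}
Fix $D$ and $k+l=K$. In the state $e^{-it\cH}\phi_K$, the probability of
finding $k$ magnons to the left of $-D$ and $l$ magnons to the right of
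$D$ tends to $\Pr(K_L=k,K_R=l)/w_K$ as $t\to\infty$.
\end{lemma}

String expansions on the infinite line are developed in
Ref.~\cite{Plancherel}. The proof below does not rely on them, because
completeness for $\phi_K$ follows from a sum rule.

\begin{proof}
\emph{Bethe functions.} Put $z(u)=(q-u)/(1-qu)$. Then
$1+z(u_1)z(u_2)-2\Delta z(u_1)$ equals $u_1-\tau u_2$ times a symmetric
factor. The Bethe solutions of $\cH\Psi=\varepsilon\Psi$ are thus
\begin{equation}\label{bethe}
\Psi_u(x_1,\dots,x_K)=\sum_{\sigma\in S_K}\prod_{i<j}
\frac{u_{\sigma_i}-\tau u_{\sigma_j}}{u_{\sigma_i}-u_{\sigma_j}}
\prod_jz(u_{\sigma_j})^{x_j},
\end{equation}
with $\varepsilon=\sum_j[2\Delta-z(u_j)-1/z(u_j)]$. A string consists of
$u_j=q^{2j-n-1}e^{i\theta}$, $j=1,\dots,n$. With
$a_j=1-q^{2j-n}e^{i\theta}$ one has $z(u_j)=qa_{j-1}/a_j$, and so
\begin{equation}
\zeta_j:=\prod_{i>j}z(u_i)=\frac{q^{n-j}a_j}{a_n},\qquad
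1-|\zeta_j|^2=\frac{(1-\tau^j)(1-\tau^{n-j})}{|a_n|^2}.
\end{equation}
Hence $\zeta_0=e^{ip}$ is a phase and $|\zeta_j|<1$ for $0<j<n$. The
momentum, energy and velocity of the string satisfy
\begin{equation}\label{vel}
\frac{dp}{d\theta}=\frac{1-\tau^n}{|a_n|^2},\quad
\varepsilon=(q^{-1}-q)\frac{dp}{d\theta},\quad
v=\frac{d\varepsilon}{dp}=-\frac{2(q^{-1}-q)q^n\sin\theta}{|a_n|^2}.
\end{equation}
Strings in the upper half plane therefore move to the left.

\emph{Wave packets.} Fix lengths $\mathbf n=(n_1,\dots,n_r)$ with sum
$K$. Let $\Theta_{\mathbf n}$ be the open set of pairwise distinct
angles for which the velocities are nonzero and $v_1<\dots<v_r$. For
continuous $g$ with compact support in $\Theta_{\mathbf n}$, put
$\Psi[g]=\int g\,\Psi_u\prod_sd\theta_s/2\pi$.

A permutation contributes to Eq.~(\ref{bethe}) only if it keeps the
order inside each string. A string with first magnon at $y$ and
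successive gaps $b_j\ge1$ then gives the factor
$e^{ipy}\prod_{j=1}^{n-1}\zeta_j^{b_j}$. Each term of $\Psi[g]$ is thus
a free wave packet in $y_1,\dots,y_r$, square summable in the gaps, and
restricted to the region where the magnons are ordered as $\sigma$
prescribes. By Parseval's identity $\Psi[g]$ is normalizable. Since
$\cH$ is bounded at fixed $K$, time evolution multiplies $g$ by
$e^{-it\sum\varepsilon_s}$.

For an unrestricted packet, the law of the gaps does not depend on $t$.
The vector $(y_s/t)$ converges in law to $(v_s)$, as its characteristic
function shows. With probability tending to one, the strings are
therefore separated and ordered as $1,\dots,r$. So every term except the
identity permutation tends to zero in norm, and the restriction on that
term becomes irrelevant.

Packets with different $\mathbf n$ end up with different cluster sizes,
so they are orthogonal. Conservation of the norm gives
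$\|\Psi[g]\|^2=\int|g|^2\mathcal G\prod_sd\theta_s/2\pi$, where
$\mathcal G$ comes from the identity term alone. Each string contributes
its internal coefficient squared, its sum over gaps and the Jacobian
$d\theta/dp$:
\[
\frac{(\tau)_n^2}{(1-\tau)^{2n}}\cdot
\frac{\tau^{n(n-1)/2}\prod_{j=1}^{n-1}|a_j|^2}{(\tau)_{n-1}^2}\cdot
\frac{|a_n|^2}{1-\tau^n}.
\]
Each string is invariant under $u\mapsto1/\bar u$. A pair of strings
therefore contributes the telescoping product
\[
\prod_{u,u'}\frac{(u-\tau u')(\tau u-u')}{(u-u')^2}
=\tau^{nn'}\frac{|1-\alpha\bar\alpha'|^2}{|\alpha-\alpha'|^2}.
\]
By Cauchy's determinant formula,
\begin{equation}\label{norm}
\mathcal G=\frac{\tau^{K(K-1)/2}}{(1-\tau)^{2K}}\;
\frac{\prod_s\prod_{j=1}^{n_s}|a_j^{(s)}|^2}
{\det[1/(1-\alpha_s\bar\alpha_{s'})]} .
\end{equation}
The map $g\mapsto\Psi[g]$ extends to an isometry on
$\bigoplus_{\mathbf n}L^2(\Theta_{\mathbf n},\mathcal G)$. By density,
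every vector in its range splits into strings whose asymptotic law is
$|g|^2\mathcal G$.

\emph{Overlaps.} We claim that
\begin{equation}\label{overlap}
\mathcal I_K:=\sum_{1\le x_1<\dots<x_K}q^{\sum x_j}\Psi_u
=\frac{\tau^{K(K+1)/2}}{(1-\tau)^K}\prod_j\left(1-\frac{u_j}q\right).
\end{equation}
This is a form of an identity of Tracy and Widom \cite{TW}. To prove it,
take the $u_j$ small and put $Z=\prod_jqz(u_j)$ and
$A_j=\prod_{i\ne j}(u_j-\tau u_i)/(u_j-u_i)$. Summation over $x_1$ gives
\[
\mathcal I_K=\frac Z{1-Z}\sum_jA_j\,\mathcal I_{K-1}(u\setminus u_j).
\]
Subtracting the partial fraction expansions of
$\prod_j(y-\tau u_j)/(y-u_j)$ at $y=q$ and $y=0$ gives
\[
(1-\tau)\sum_j\frac{A_j}{1-u_j/q}=\tau^K\frac{1-Z}Z .
\]
Equation (\ref{overlap}) follows by induction. It remains true for
strings at almost all angles. Indeed, the geometric series of the
surviving terms still converge. The denominators of the other terms are
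rational in the $e^{i\theta_s}$ and do not vanish identically, since
$qz(0)=\tau$.

\emph{Sum rule.} On a string, $1-u_j/q=a_{j-1}$ and
$|a_0|^2=\tau^{-n}|a_n|^2$. The amplitudes $q^{\sum x_j}$ have squared
norm $\tau^{K(K+1)/2}/(\tau)_K$. By Eqs.~(\ref{norm}) and
(\ref{overlap}), the projection of $\phi_K$ on the range of the isometry
has
\[
|g|^2\mathcal G=\frac{(\tau)_K}{\tau^{K(K+1)/2}}
\frac{|\mathcal I_K|^2}{\mathcal G}
=(\tau)_K\det\left[\frac1{1-\alpha_s\bar\alpha_{s'}}\right].
\]
Ordering by velocity lists almost every set of strings exactly once, and
$\prod_s|\alpha_s|^2=\tau^K$. This is therefore the law (\ref{dpp})
conditioned on $K$, and by Eq.~(\ref{gen}) its total mass is one. Hence
$\phi_K$ lies in the range, and Eq.~(\ref{vel}) completes the proof.
\end{proof}

\subsubsection{Proof of Theorem 2}

We use the quantum group symmetry of $\cH$ \cite{PS}, which was applied
to the excitations of a kink in Ref.~\cite{NSS}. For an interval $I$,
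with all sums restricted to $I$, let
\[
E_I=\sum_xq^{-\frac12\sum_{y<x}\sigma^z_y}\,\sigma^+_x\,
q^{\frac12\sum_{y>x}\sigma^z_y},\qquad F_I=E_I^\dagger,\qquad
S^z_I=\tfrac12\sum_x\sigma^z_x .
\]
The following facts are standard \cite{PS}. These operators commute with
the $e_x$ inside $I$, and for adjacent intervals
$E_{I\cup I'}=E_Iq^{S^z_{I'}}+q^{-S^z_I}E_{I'}$. Tensor products split
into orthogonal multiplets by the usual rules for adding spins. In a
multiplet of spin $J$, the operator $E_I$ raises $S^z_I=m$ with matrix
element $\sqrt{[J-m][J+m+1]}$, where $[j]=(q^{-j}-q^j)/(q^{-1}-q)$. The
multiplet of maximal spin consists of the unit vectors $|j\rangle$ with
$j$ up spins and amplitudes proportional to $q^{\sum x}$.

Call $\hat K_I=|I|/2-J$ the deficit of $I$. Deficits of nested or
disjoint intervals commute with each other and with the operators $E,F$
of the whole chain.

\emph{Decomposition of the wall.} The state $\DW=|L\rangle|0\rangle$
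lies in the product of the maximal multiplets of the two halves. This
product contains one multiplet for each deficit $K=0,\dots,L$. Let
$w_K^{(L)}$ be the weight of $\DW$ in it. Computing $\|E^r\DW\|^2$ in
two ways gives
\[
\sum_Kw_K^{(L)}\prod_{j=1}^r[L-K+j][L-K-j+1]
=q^{-rL}\prod_{j=1}^r[j][L-j+1].
\]
Equivalently,
\[
\sum_Kw^{(L)}_K\tau^{rK}\prod_{j=1}^r(1-\tau^{L-K+j})(1-\tau^{L-K-j+1})
=(\tau)_r\prod_{j=1}^r(1-\tau^{L-j+1}).
\]
The product on the left lies in $[0,1]$ and tends to one at fixed $K$.
Thus $\sum_Kw_K^{(L)}\tau^{rK}\to(\tau)_r=\sum_Kw_K\tau^{rK}$. Moments
determine the law of the bounded variable $\tau^K$, so
$w^{(L)}_K\to w_K$.

Write the lowest vector of the multiplet as
$\chi_K=\sum_{j=0}^Kc_j|j\rangle|K-j\rangle$. The condition $F\chi_K=0$
reads
\[
c_{j+1}f_{j+1}\,q^{-L/2+K-j-1}+c_jf_{K-j}\,q^{L/2-j}=0,\qquad
f_j=\sqrt{[j][L-j+1]}.
\]
Hence $c_{j+1}/c_j=O(q^L)$, so $\chi_K\to\phi_K$. At fixed $t$ the
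evolved vectors converge as well.

\emph{Counting the emitted magnons.} Let $A$ act inside the window
$-R<x\le R$. Let $\Pi_{kl}$ project on the states with deficit $k$ to
the left of the window, deficit $l$ to its right, and total deficit
$K=k+l$. Since $\Pi_{kl}$ and $\cH$ commute with the quantum group,
\begin{equation}\label{reduce}
\|\Pi_{kl}\psi_t\|^2=w^{(L)}_K\,\|\Pi_{kl}e^{-it\cH}\chi_K\|^2 .
\end{equation}

The deficit of an interval counts its magnons when these are far from
its left end. To see this, let a unit vector $\chi$ have $k$ magnons in
an interval $I$, all at distance at least $D$ from the left end. The
definition of $F_I$ gives $\|F_I\chi\|\le c\,q^{D-|I|/2}$, where $c$
depends only on $k$ and $q$. On the other hand,
$E_IF_I=[k-\hat K_I][\,|I|-k-\hat K_I+1]$ is at least $q^{2k-|I|}$
wherever $\hat K_I\ne k$. The component of $\chi$ with $\hat K_I\neq k$
therefore has norm $O(q^D)$, uniformly in $|I|$.

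Apply this to the two outer intervals in Eq.~(\ref{reduce}); their
magnon numbers commute with their deficits. For the left interval,
$D$ becomes arbitrarily large as $L\to\infty$. For the right interval it
does so as $t\to\infty$, by the Lemma. Hence
\begin{equation}\label{liminf}
\liminf_{t\to\infty}\liminf_{L\to\infty}\|\Pi_{kl}\psi_t\|^2
\ge\Pr(K_L=k,K_R=l).
\end{equation}
The $\Pi_{kl}$ are mutually orthogonal, and the right-hand sides add up
to one. So the weights converge to these values, and finitely many pairs
$(k,l)$ carry all but an arbitrarily small part of the norm.

\emph{The state of the window.} Since $A$ commutes with the two outer
deficits, different pairs $(k,l)$ do not interfere. On the range of
$\Pi_{kl}$, the total spin $L-k-l$ is the sum of the two outer spins and
$R$. This forces the window to have its maximal spin $R$, and the three
multiplets to be coupled maximally.

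A unitary map acting outside the window identifies the outer multiplets
with the maximal multiplets of intervals shorter by $2k$ and $2l$ sites.
Since $S^z=0$, the window has the same reduced state as the vector
$|L-k-l\rangle$ on the sites $-L+2k<x\le L-2l$. When its up spins are
packed to the left, the last one is at $k-l$. As $L\to\infty$ this
vector tends to $\Omega_{k-l}$, which proves Eq.~(\ref{main}).
\hfill$\square$

\subsubsection{Proof of the Corollary}

Let $\kappa(x)$ denote the probability of an up spin at $x$ in
$\Omega_0$. Flipping this spin gives a configuration of $\Omega_{-1}$
and lowers the displacement by $x$. Hence
$\kappa(x)=\tau^x[1-\kappa(x+1)]$, and iteration gives the stated
series. So $\bar n_x$ is the limiting probability of an up spin.
Because $e_x\Omega_m=0$, the limiting state has
$\rho_{\dn\up}=\tau\rho_{\up\dn}$ and $\gamma=q\rho_{\up\dn}$. Thus
$\rho_{\up\dn}=d_x$, and Eq.~(\ref{conc}) becomes Eq.~(\ref{Cinf}).

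Reflection combined with a spin flip gives $\kappa(1-x)=1-\kappa(x)$ and
$C^\infty_{-x}=C^\infty_x$. With
$\mu_m=\kappa(m)-\kappa(m+1)=\mu_{-m}\in[0,1]$, the central bond has
\begin{equation}\label{C0}
C_0^\infty=\max\left\{0,\;\frac{1+q}{1-q}M-1\right\},\qquad
M=\sum_mP_m\mu_m .
\end{equation}

(i) By Eq.~(\ref{gen}), the number of strings is a sum of independent
Bernoulli variables with means $\tau^a$. Two or more strings thus occur
with probability at most $\sum_{a<b}\tau^{a+b}$. Keeping the terms
$r=0,1$ of Eq.~(\ref{dpp}) gives
\begin{equation}\label{Mbound}
0\le M-(\tau)_\infty\Big[\mu_0+\sum_{n\ge1}
\frac{\mu_n\tau^n}{1-\tau^n}\Big]\le\frac{\tau^3}{(1-\tau)(1-\tau^2)} .
\end{equation}
In particular $M=1-3\tau+O(\tau^2)$, which yields the expansion. Also
$M\ge(1-\tau-\tau^2)(1-2\tau)\ge1-3\tau$. Hence
$C_0^\infty\ge q(2-3q-3q^2)/(1-q)$, which is positive for
$\Delta\ge4/3$.

(ii) Put $\tau=e^{-\eta}$. The classical partial fraction expansion of
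the reciprocal theta function \cite{Garvan} states that
\[
\sum_m\mu_me^{im\xi}
=\prod_{j\ge1}\frac{(1-\tau^j)^2}{|1-\tau^je^{i\xi}|^2}
=\prod_{j\ge1}\left[1+\frac{\sin^2(\xi/2)}{\sinh^2(j\eta/2)}\right]^{-1}.
\]
For $\xi=\eta y$ and $\eta\to0$, the product tends to
$\pi y/\sinh\pi y$. On $|\xi|\le\pi$ its first factor bounds it by
$1/(1+cy^2)$. Fourier inversion gives
$4\mu_m/\eta=\mathrm{sech}^2(\eta m/2)+o(1)$ uniformly in $m$, so
\begin{equation}\label{sech}
\frac{1+q}{1-q}M=\mathbb E\,\mathrm{sech}^2(\eta X/2)+o(1).
\end{equation}
It suffices to show that $\eta X$ does not tend to zero in probability
along any sequence $\eta\to0$.

A law of the form (\ref{dpp}) with kernel $\mathsf L$ is a determinantal
process with correlation kernel $\mathsf L(1+\mathsf L)^{-1}$
\cite{Borodin}. Here this kernel is
$\sum_a(1-\tau^a)(\alpha\bar\beta)^a$. It is Hermitian, so disjoint
regions are negatively correlated and $\mathrm{Cov}(K_L,K_R)\le0$. With
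Eq.~(\ref{gen}),
\[
\mathbb E(\eta X)^2\ge\eta^2\,\mathrm{Var}K
\ge\frac{\eta^2\tau}{(1-\tau)^2}\to1 .
\]
Next, $\det(1+B)\le e^{\mathrm{Tr}B}$ for Hermitian trace-class
$B\ge-1$. Applied to the generating functional of the process, this
gives
\[
\ln\mathbb E\,e^{\pm\eta X/2}\le\sum_{a,n\ge1}(1-\tau^a)\tau^{an}
\left(\cosh\frac{\eta n}2-1\right)
\le\frac{\eta^3}8\sum_{a,n\ge1}an^2e^{-\eta n(a-1/2)}.
\]
The right side is at most $c\sum_aa/(a-\frac12)^3$, uniformly in $\eta$.
So $(\eta X)^2$ is uniformly integrable and its mean stays away from
zero. This proves (ii).

(iii) Let $x\ge1$. From $P_m\le\Pr(K\ge|m|)\le\tau^{|m|}/(1-\tau)$ and
$\kappa(y)\le\min\{1,\tau^y\}$ we get
$d_x\le\bar n_x\le(x+2)\tau^x/(1-\tau)^2$. The sharp configurations in
$\Omega_{x+1}$ and $\Omega_0$ give
\[
\rho_{\up\up}\ge(\tau)_\infty P_{x+1}\ge\tfrac12(\tau)_\infty^2\tau^{x+1},
\qquad \rho_{\dn\dn}\ge(\tau)_\infty P_0\ge(\tau)^2_\infty .
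\]
Thus $C_x^\infty=0$ whenever
$2(x+2)^2\tau^x\le(1-\tau)^4(\tau)_\infty^4$, which holds for all large
$x$. For $\Delta\ge3/2$ and $x\ge3$, the left side is below $0.16$ and
the right side is above $0.25$. \hfill$\square$

Equation (\ref{Mbound}) gives $0.369<C_0^\infty<0.379$ at $J_z=1.5$ and
$0.378<C_0^\infty<0.380$ at $J_z=2$. Reference \cite{RenZhu} found
oscillations around $0.40$ in both cases and read this as saturation.
The two limits are indeed nearly equal, but the concurrence decays as
$1/|J_z|$ at larger anisotropy. The bond $(25,26)$ of that work
corresponds to $x=-5$, and part (iii) accounts for its loss of
entanglement.

\subsection{Domain Wall Quench in the Isotropic Chain}

At $\Delta=1$ we have $e_x=1-\cP_{x,x+1}$, where $\cP_{xy}$ exchanges
two spins. Let $\cN(t)$ be the mean number of up spins at $x\ge1$. It
equals the mean number of down spins at $x\le0$.

\begin{theorem}
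Let $\Delta=1$. For every bond,
$t^{-1}\int_0^tC_{x,x+1}(t')\,dt'\to0$. There are constants $c,c'>0$
such that, for all large $t$,
\begin{equation}\label{transport}
c\sqrt t\le\cN(t)\le c'\sqrt t\,\ln t .
\end{equation}
\end{theorem}

End effects are controlled as follows. Let $y$ be the position of the
rightmost up spin. The part of $\cH$ that changes $y$ is
$-(V+V^\dagger)$, where $V$ raises $y$ by one and $\|V\|\le1$. Hence
$\|e^y\psi_t\|\le e^{2t\sinh1}$. The leftmost down spin is treated in
the same way. So, for every $L$,
\begin{equation}\label{cone}
\|\text{part of $\psi_t$ with a reversed spin outside }
-\ell<x\le\ell\,\|\le2e^{3t-\ell}.
\end{equation}

\subsubsection{Loss of entanglement}

Put $k_x=i[e_x,e_{x+1}]$, $f_x=i[k_x,e_{x+2}]$,
$s_x=e_xe_{x+1}+e_{x+1}e_x$ and $Q=\sum_xk_x$. The relations
$e_x^2=2e_x$ and $e_xe_{x\pm1}e_x=e_x$ give
\begin{align}
i[\cH,k_x]&=(f_{x-1}+2e_x)-(f_x+2e_{x+1}),\label{c1}\\
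i[Q,e_x]&=(f_{x-2}+f_{x-1}-2s_{x-1})-(f_{x-1}+f_x-2s_x).\label{c2}
\end{align}
The operator $B=\sum_xxe_x$ annihilates $\DW$ and obeys $i[\cH,B]=Q$,
while $[\cH,Q]$ consists of end terms. By Eq.~(\ref{cone}),
$(B-tQ)\psi_t\to0$ as $L\to\infty$. This is the emergent eigenstate
relation of Ref.~\cite{Vidmar}. It implies
$\langle[Q,A]\rangle=O(1/t)$ for each local $A$.

Let $\omega$ be a limit point of the time-averaged state. Then
$\omega([\cH,A])=\omega([Q,A])=0$, and energy conservation gives
$\sum_x\omega(e_x)\le1$. By Eqs.~(\ref{c1}) and (\ref{c2}), the numbers
$\omega(f_x+2e_{x+1})$ and $\omega(f_{x-1}+f_x-2s_x)$ do not depend on
$x$. By the Schwarz inequality they tend to zero as $x\to\infty$, so
they vanish.

Eliminating $f$ and writing $h=e_x+e_{x+1}$, we obtain
$\omega(s_x+h)=\omega(h^2-h)=0$. The eigenvalues of $h$ are $0,1,3$, so
$\omega$ is supported on $h\in\{0,1\}$. Both $e_x$ and $e_{x+1}$
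annihilate the eigenspace $h=0$. On the eigenspace $h=1$ one has
$\cP_{x,x+2}=-1$, and this exchange anticommutes with $e_x-e_{x+1}$.
Hence $\omega(e_x)=\omega(e_{x+1})$, and summability forces
$\omega(e_x)=0$.

The state of any $R$ consecutive qubits therefore lies in the symmetric
subspace, up to an error whose time average tends to zero. Symmetric
states have concurrence at most $2/R$ \cite{KBI}. The concurrence is
continuous and $R$ is arbitrary, so the first claim follows.

\subsubsection{Upper bound on the transfer}

Let an auxiliary spin $\vec S$ of dimension $n=2S+1\ge2$ pass through
the chain. Let $\Pi_x=(S-\vec S\cdot\vec\sigma_x)/n$ be the projector on
joint spin $S-\frac12$, and define
\begin{equation}
\cL_x(u)=\frac{u+i(\vec S\cdot\vec\sigma_x+\frac12)}{u+in/2}
=1-\frac{in\,\Pi_x}{u+in/2},\qquad T(u)=\cL_L\cdots\cL_{-L+1}.
\end{equation}
These operators are unitary for real $u$. The identity
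$(\vec\sigma_x-\vec\sigma_y)\cP_{xy}=-i\vec\sigma_x\times\vec\sigma_y$
gives
\begin{equation}\label{suth}
[\Pi_x,\Pi_y]=\frac{\cP_{xy}(\Pi_y-\Pi_x)}n,\qquad
[\cH,T]=\frac{i\,(T'-T'')}{u+in/2}.
\end{equation}
Here $T'$ and $T''$ are $T$ with the factors $\cL_L$ and $\cL_{-L+1}$
omitted, respectively. The second formula is Sutherland's relation
\cite{Sutherland}.

\emph{A positive conserved quantity.} Start the auxiliary spin in its
highest state $|S\rangle$, and put
\[
\Phi_x=\cL_{x-1}(0)\cdots\cL_{-L+1}(0)\,|S\rangle\psi_t,\qquad
\delta_x=\|\Pi_x\Phi_x\|,\qquad\Lambda(t)=\sum_x\delta_x^2 .
\]
This is a version of the quasilocal charges of Ref.~\cite{IMP}. Such
charges are also the main tool of Ref.~\cite{Takasan}. We claim that,
for every $t$,
\begin{equation}\label{charge}
\lim_{L\to\infty}\Lambda(t)=\frac n4\sum_{j=1}^{n-1}\frac1j .
\end{equation}

At $t=0$ the left half contributes nothing. Among down spins, the label
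$j=S+S^z$ performs a Markov chain. It drops by one at each site with
probability $j(n-j)/(u^2+n^2/4)$, and each site contributes $j/n$ to
$\Lambda$. At $u=0$ the level $j$ thus contributes $n/[4(n-j)]$ on
average. Summing over $1\le j\le n-1$ gives Eq.~(\ref{charge}) at $t=0$.

Now fix $t$ and $n$, and let $\Xi_t(u)=T(u)|S\rangle\psi_t$ with
$-1\le u\le1$. By Eq.~(\ref{cone}) and the Markov chain, the first spin
is up, the last spin is down, and the auxiliary spin reaches the last
site in the state $|{-S}\rangle$, up to an error $O(e^{-cL})$. Both $T'$
and $T''$ then act as $T$. By Eq.~(\ref{suth}),
$\langle\Xi_t(0)|\Xi_t(u)\rangle$ is conserved up to $O(e^{-cL})$. This
overlap equals $1+4iu\Lambda(t)/n+O(u^2L^2)$. Choosing $u=L^{-3}$ proves
Eq.~(\ref{charge}).

\emph{Alignment at distance $r$.} Take $n=r+1$ and $y=x+r$. The operator
$\Pi_x+\Pi_y$ is nonnegative, commutes with $\cP_{xy}$, and equals
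$1-1/n$ on the singlet. Hence $1-\cP_{xy}\le4(\Pi_x+\Pi_y)$. With
$\beta_z=\|\Pi_y\Phi_z\|$, this gives
$\langle1-\cP_{xy}\rangle\le4(\delta_x^2+\beta_x^2)$.

Since $\Phi_z=(1-2\Pi_z)\Phi_{z+1}$, Eq.~(\ref{suth}) yields
$\beta_z\le(1+2/n)\beta_{z+1}+2\delta_z/n$ for $x\le z<y$. Starting from
$\beta_y=\delta_y$, we find
\[
\beta_x\le e^2\Big(\delta_{x+r}+\frac2n\sum_{z=x}^{x+r-1}\delta_z\Big).
\]
Minkowski's inequality gives $\sum_x\beta_x^2\le9e^4\Lambda$. By
Eq.~(\ref{charge}), uniformly in time,
\begin{equation}\label{align}
\Gamma(r):=\sum_x\langle1-\cP_{x,x+r}\rangle\le c\,r\ln(2r).
\end{equation}

\emph{The current.} Let
$j_{xy}=i(\sigma^-_x\sigma^+_y-\sigma^+_x\sigma^-_y)$, which has norm
one. The mean number $\cN_y$ of up spins to the right of $y$ obeys
$\dot\cN_y=\langle j_{y,y+1}\rangle$.

The Hermitian operator $j_{xy}+j_{yz}+j_{zx}$ is odd under every
exchange of the three sites. Three qubits have no totally antisymmetric
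state, so this operator annihilates their symmetric subspace. On the
orthogonal complement $2-\cP_{xy}-\cP_{yz}\ge1$. Therefore
\begin{equation}\label{tri}
|\langle j_{xy}+j_{yz}-j_{xz}\rangle|\le3\,\langle2-\cP_{xy}-\cP_{yz}\rangle .
\end{equation}

Let $\ell$ be a power of two. Bisect $j_{x,x+\ell}$ repeatedly with
Eq.~(\ref{tri}), and average over $x=0,\dots,\ell-1$. Each pair of sites
at distance $r$ occurs for at most $\ell/r$ values of $x$. Hence
\[
\Big|\frac1\ell\sum_{x=0}^{\ell-1}\sum_{y=x}^{x+\ell-1}\dot\cN_y\Big|
\le1+3\sum_{r=1,2,4,\dots,\ell/2}\frac{\Gamma(r)}r\le c\ln^2(2\ell).
\]
For these $y$ we have $\cN_y(0)=0$ and $\cN_y\ge\cN-2\ell$. Integration
in time gives $\cN(t)\le2\ell+c\,t\ln^2(2\ell)/\ell$. Taking $\ell$ of
order $\sqrt t\ln t$ proves the upper bound.

\subsubsection{Lower bound on the transfer}

By Eq.~(\ref{cone}) and Duhamel's formula, the chain with
$L=\lceil4t\rceil$ reproduces $\cN(t)$ up to $o(1)$, so we work with
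this chain. Take $S=\frac12$, so that $\cL_x=(u+i\cP)/(u+i)$, where $\cP$
exchanges the auxiliary spin with site $x$. Put $b=u/(u+i)$ and
$\mathcal A=\langle\up|T(u)|\up\rangle$, and let
$\sqrt t\le u\le2\sqrt t$.

\emph{An eigenvalue that records the time.} One has
$\mathcal A\DW=b^L\DW$. Consider configurations whose first spin is up
and whose last spin is down. On these, omitting $\cL_{-L+1}$ leaves
$\mathcal A$ unchanged, and omitting $\cL_L$ divides it by $b$. Equation
(\ref{suth}) then reads $[\cH,\mathcal A]=-\mathcal A/[u(u+i)]$. With
Eq.~(\ref{cone}) it follows that
\begin{equation}\label{eig}
\mathcal A\psi_t=b^Le^{-it/[u(u+i)]}\,\psi_t+O(te^{-t}).
\end{equation}

\emph{Trace formulas.} As in classical inverse scattering, the number of
reversed spins is an integral over the spectral parameter. Write
$T=T_RT_L$ for the two halves of the chain, and define
\begin{align*}
g_L(w)&=1-\langle\up,\psi_t|T_L(w)|\up,\psi_t\rangle,\\
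g_R(w)&=1-\langle\dn,\psi_t|\cL_1(w)\cdots\cL_L(w)|\dn,\psi_t\rangle .
\end{align*}
Both functions are rational, have no pole except $w=-i$, and equal
$i\cN/w+O(w^{-2})$ at infinity. Closing the contour in the upper half
plane gives $\int_{\mathbb R}\mathrm{Re}\,g_{L,R}\,dw=\pi\cN$. For a
unitary $U$ and a unit vector $\chi$, one has
$\|(U-1)\chi\|^2=2\,\mathrm{Re}(1-\langle\chi|U|\chi\rangle)$. Hence
\begin{equation}\label{trace}
\int_{\mathbb R}\|(T_L-1)|\up,\psi_t\rangle\|^2\,dw=2\pi\cN,\qquad
\int_{\mathbb R}|g_R|^2\,dw\le2\pi\cN .
\end{equation}

Transposition in the auxiliary space sends $\cP$ to
$\sigma^y(1-\cP)\sigma^y$. It therefore sends $\cL_x(u)$ to
$b\,\sigma^y\cL_x(-u-i)\sigma^y$, and
\[
\langle\up,\psi_t|T_R(u)|\up,\psi_t\rangle=b^L[1-g_R(-u-i)].
\]
Comparison with the expectation value of Eq.~(\ref{eig}) gives
\begin{equation}\label{key}
\left|e^{-it/[u(u+i)]}-1\right|\le|g_R(-u-i)|
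+|b|^{-L}\,\|(T_L(u)-1)|\up,\psi_t\rangle\|+o(1).
\end{equation}

The function $\tilde g(w)=g_R(w)[(w+i)/(w-i)]^L$ belongs to the Hardy
space $H^2$ of the lower half plane, and $|\tilde g|=|g_R|$ on the real
line. Hence $\int_{\mathbb R}|\tilde g(-u-i)|^2du\le2\pi\cN$. Moreover,
\[
|g_R(-u-i)|=(1+4/u^2)^{L/2}\,|\tilde g(-u-i)| .
\]
This prefactor and $|b|^{-L}$ are bounded, because $L/u^2\le5$.

Since $t/u^2\in[\frac14,1]$, the left side of Eq.~(\ref{key}) exceeds
$1/5$ for large $t$. Square Eq.~(\ref{key}), integrate over
$\sqrt t\le u\le2\sqrt t$, and use Eq.~(\ref{trace}). The result is
$\cN(t)\ge c\sqrt t$, which completes the proof of Theorem 3.
\hfill$\square$

\section{Discussion}

For the domain wall with $|J_z|>1$, the long-time limit of every local
observable has been obtained. An emitted string of length $n$ shifts the
kink by $n$ sites, and the law of the total shift is
Eq.~(\ref{Pm}). This random recoil reduces the pairwise entanglement of
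the kink. Near $|J_z|=1$ it is comparable to the width of the kink and
makes the central pair separable. If $t\to\infty$ is taken first, the
profile in this regime is thus broader than the classical kink discussed
in Ref.~\cite{MPP}.

At $|J_z|=1$ the wall melts with exponent $1/2$, which excludes $0.6$ as
an asymptotic value, and its pairwise entanglement disappears in the
time average. The two quenches have different thresholds. The N\'eel
quench leaves entangled pairs for every $|J_z|>1$, whereas the center of
the wall needs a strictly larger anisotropy.

Several questions remain. Parts (i) and (ii) of the Corollary place the
onset of central entanglement between $1$ and $4/3$, but they do not
show that it is a single point. The logarithmic factor in
Eq.~(\ref{transport}) is bounded but not determined. The late-time
concurrence of the wall for $0<|J_z|<1$ is not treated here.

\begin{thebibliography}{99}
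\bibitem{Amico} L. Amico, R. Fazio, A. Osterloh, and V. Vedral,
Rev. Mod. Phys. \textbf{80}, 517 (2008).
\bibitem{RenZhu} J. Ren and S. Zhu, arXiv:1006.1417.
\bibitem{Wouters} B. Wouters \emph{et al.}, Phys. Rev. Lett.
\textbf{113}, 117202 (2014); B. Pozsgay \emph{et al.}, Phys. Rev. Lett.
\textbf{113}, 117203 (2014).
\bibitem{Antal} T. Antal, Z. R\'acz, A. R\'akos, and G. M. Sch\"utz,
Phys. Rev. E \textbf{59}, 4912 (1999).
\bibitem{Collura} M. Collura, A. De Luca, and J. Viti, arXiv:1707.06218;
M. Collura, A. De Luca, P. Calabrese, and J. Dubail, arXiv:2001.04948.
\bibitem{Gobert} D. Gobert, C. Kollath, U. Schollw\"ock, and
G. Sch\"utz, Phys. Rev. E \textbf{71}, 036102 (2005).
\bibitem{Mossel} J. Mossel and J.-S. Caux, arXiv:1002.3988.
\bibitem{Stephan} J.-M. St\'ephan, arXiv:1707.06625.
\bibitem{MPP} G. Misguich, N. Pavloff, and V. Pasquier, SciPost Phys.
\textbf{7}, 025 (2019).
\bibitem{MMK} G. Misguich, K. Mallick, and P. L. Krapivsky, Phys. Rev. B
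\textbf{96}, 195151 (2017).
\bibitem{Gamayun} O. Gamayun, Y. Miao, and E. Ilievski, Phys. Rev. B
\textbf{99}, 140301(R) (2019).
\bibitem{Takasan} K. Takasan, arXiv:2612.51189.
\bibitem{LR} E. H. Lieb and D. W. Robinson, Commun. Math. Phys.
\textbf{28}, 251 (1972).
\bibitem{Wootters} W. K. Wootters, Phys. Rev. Lett. \textbf{80}, 2245
(1998); K. M. O'Connor and W. K. Wootters, Phys. Rev. A \textbf{63},
052302 (2001).
\bibitem{kinks} F. C. Alcaraz, S. R. Salinas, and W. F. Wreszinski,
Phys. Rev. Lett. \textbf{75}, 930 (1995); C.-T. Gottstein and
R. F. Werner, arXiv:cond-mat/9501123.
\bibitem{Plancherel} D. Babbitt and E. Gutkin, Lett. Math. Phys.
\textbf{20}, 91 (1990); A. Borodin, I. Corwin, L. Petrov, and
T. Sasamoto, Commun. Math. Phys. \textbf{339}, 1167 (2015).
\bibitem{TW} C. A. Tracy and H. Widom, Commun. Math. Phys. \textbf{279},
815 (2008).
\bibitem{PS} V. Pasquier and H. Saleur, Nucl. Phys. B \textbf{330}, 523
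(1990).
\bibitem{NSS} B. Nachtergaele, W. Spitzer, and S. Starr,
arXiv:math-ph/0508049.
\bibitem{Garvan} F. G. Garvan, Trans. Amer. Math. Soc. \textbf{305}, 47
(1988).
\bibitem{Borodin} O. Macchi, Adv. Appl. Probab. \textbf{7}, 83 (1975);
A. Borodin, arXiv:0911.1153.
\bibitem{Vidmar} L. Vidmar, D. Iyer, and M. Rigol, Phys. Rev. X
\textbf{7}, 021012 (2017).
\bibitem{KBI} M. Koashi, V. Bu\v zek, and N. Imoto, Phys. Rev. A
\textbf{62}, 050302(R) (2000).
\bibitem{Sutherland} B. Sutherland, J. Math. Phys. \textbf{11}, 3183
(1970).
\bibitem{IMP} E. Ilievski, M. Medenjak, and T. Prosen, Phys. Rev. Lett.
\textbf{115}, 120601 (2015).
\end{thebibliography}

\end{document}
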